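\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{tA}{Theorem 1}
\newtheorem*{tB}{Theorem 2}
\newtheorem*{tC}{Theorem 3}
\newtheorem*{tD}{Theorem 4}
\newtheorem*{cE}{Corollary 5}

\begin{document}

\title[A Nonlinear Carleson Theorem]{A Nonlinear Carleson Theorem for\\ Discrete Schr\"odinger Operators with\\ Square Summable Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $V\in\ell^2$, then at almost every energy in $(-2,2)$ all solutions of the discrete Schr\"odinger equation are bounded. This is the endpoint left open by the work of Christ and Kiselev. The same holds if the bound states obey $\sum(|E_j|-2)^{1/2}<\infty$. Both statements follow from a theorem on arbitrary canonical systems: if the Szeg\H o condition holds on an interval, then at almost every point of that interval the Weyl functions of all the tails approach their boundary values uniformly. We also treat continuum operators with $L^2$ potentials, and we show that $|\varphi_n|^2w\to1$ almost everywhere for the orthonormal polynomials of any Szeg\H o measure on the unit circle.
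\end{abstract}

\maketitle

\section{Introduction}

We study the half-line operator
\begin{equation}\label{H}
(Hu)(n)=u(n+1)+u(n-1)+V(n)u(n),\qquad n\ge1,
\end{equation}
where $V$ is real and bounded and $u(0)=0$. A \emph{solution} at energy $x$ is any sequence $(u(n))_{n\ge0}$ for which the right side of \eqref{H} equals $xu(n)$ for all $n\geq1$. We shall prove

\begin{tA}
Let $V\in\ell^2$. For Lebesgue almost every $x=2\cos k$, $0<k<\pi$, there is a solution with
\begin{equation}\label{asym}
|u(n)|\to1,\qquad \frac{u(n+1)}{u(n)}\to e^{-ik}.
\end{equation}
In particular, at almost every energy in $(-2,2)$, every solution is bounded.
\end{tA}

{\it Remark.} No larger $\ell^p$ will do. Bounded solutions force absolutely continuous spectrum, and for $p>2$ there are $V\in\ell^p$ with none \cite{KLS}.

\medskip
Theorem 1 closes the gap between two known results. Write $\mu$ for the spectral measure of $\delta_1$ and $\mu'$ for the density of its absolutely continuous part.

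\begin{tB}[Killip--Simon \cite{KS}; see also Deift--Killip \cite{DeK}]
Suppose that $V\in\ell^2$, or that $\sigma_\ess(H)\subset[-2,2]$ and the eigenvalues outside $[-2,2]$ obey
\begin{equation}\label{LT}
\sum_j(|E_j|-2)^{1/2}<\infty .
\end{equation}
Then for every compact interval $I\subset(-2,2)$,
\begin{equation}\label{Sz}
\int_I\log\mu'(x)\,dx>-\infty .
\end{equation}
\end{tB}

\begin{tC}[Christ--Kiselev \cite{CK}; for the discrete case see \cite{KK}]
If $V\in\ell^p$ for some $p<2$, then all solutions are bounded at almost every energy in $(-2,2)$.
\end{tC}

The sum rules behind Theorem 2 are integrals over the energy, and they give no bound at a fixed energy. To first order in $V$, such a bound is a bound on the partial sums of $\sum V(n)e^{2ikn}$. The case $p=2$ of Theorem 3 is therefore a nonlinear form of Carleson's theorem \cite{Car}.

Muscalu, Tao, and Thiele showed that the multilinear expansion used for Theorem 3 breaks down at $p=2$ \cite{MTT2}. They formulated a nonlinear Carleson conjecture and proved it in a Cantor group model \cite{MTT1}. For orthogonal polynomials in the Szeg\H o class, almost everywhere convergence in the Ces\`aro sense is due to M\'at\'e, Nevai, and Totik \cite{MNT}. See \cite{BD2,Den} for the pointwise problem and its various forms.

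The closest earlier work is that of Poltoratski \cite{Pol}, who treats pointwise convergence for Dirac systems with $L^2$ potentials by following the motion of resonances. Our proof is independent of his. As far as we know, the Schr\"odinger and Jacobi cases have remained open.

In fact the potential plays no part in our argument. All that is needed is \eqref{Sz}, and on one interval only. Consider a Jacobi matrix
\[
(Ju)(n)=a_nu(n+1)+b_nu(n)+a_{n-1}u(n-1),\qquad a_n>0,\quad a_0=1 .
\]

\begin{tD}
Let $J$ be a bounded Jacobi matrix whose spectral measure satisfies \eqref{Sz} on an interval $I$. Then for almost every $x\in I$, all solutions at energy $x$ are bounded. In particular, the orthonormal polynomials obey $\sup_n|p_n(x)|<\infty$. If also $a_n\to1$ and $b_n\to0$, then for almost every $x=2\cos k\in I$ there is a solution satisfying \eqref{asym}.
\end{tD}

Theorem 1 follows from Theorems 2 and 4. We also see that the bound states alone can control the solutions inside the band, up to and including the critical exponent.

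\begin{cE}
If $\sigma_\ess(H)\subset[-2,2]$ and \eqref{LT} holds, then the conclusions of Theorem 1 hold.
\end{cE}

\begin{proof}
By a theorem of Damanik, Hundertmark, Killip, and Simon \cite[Theorem 4.6]{DHKS}, the first hypothesis forces $V(n)\to0$. Now apply Theorems 2 and 4.
\end{proof}

{\it Remarks.} (a) The passage from bound states to the potential, and from there to solutions, was begun in \cite{DHKS} and continued in \cite{DK,DR}. For continuum operators, Damanik and Remling \cite{DR} obtained asymptotics of solutions from eigenvalue moments of any order below $\frac12$.

(b) Some quantitative hypothesis such as \eqref{Sz} is needed. Avila \cite{Av} showed that absolutely continuous spectrum alone does not make the solutions bounded.

\medskip
Theorem 4 is itself a case of Theorem \ref{T:main}, which concerns general canonical systems. Further consequences include the following.
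\begin{itemize}
\item[(i)] For $-d^2/ds^2+V$ with $V\in L^2(0,\infty)$, all solutions are bounded at almost every positive energy (Theorem \ref{T:cont}).
\item[(ii)] For a Szeg\H o measure on the circle with weight $w$, one has $|\varphi_n|^2w\to1$ almost everywhere, and there is a maximal inequality of weak type (Theorem \ref{T:opuc}). The first statement is the nonlinear Carleson conjecture for these polynomials in its almost everywhere form.
\item[(iii)] Solutions are bounded almost everywhere in the bands for $\ell^2$ perturbations of periodic Jacobi matrices. More generally, this holds for Jacobi matrices that are asymptotically $q$-periodic with square summable $q$-variation. For these, \eqref{Sz} is proved in \cite{KaS} on intervals covering almost all of the bands.
\end{itemize}
We make no claim about the convergence of phases. Also, our maximal inequality does not have the sharp dependence on the level that is conjectured in \cite{MTT1}.

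The outline of the proof is Carleson's. At each threshold $\lambda$ one counts the places where a local Fourier coefficient exceeds $\lambda$, proves an exponential estimate at each of them, and sums over $\lambda$. Two ideas let us carry this out without orthogonality.

The first concerns the choice of the local coefficient. At a position $s$, let $M_s(z)$ be the Weyl function of the system to the right, and let $N_s(z)$ be the reflected Weyl function of the system to the left. We use the hyperbolic distance between these two. The use of hyperbolic geometry here goes back to Breimesser and Pearson \cite{BP}. It allows us to add the contributions of different scales by the triangle inequality, so phases never have to be followed.

The second is a substitute for Bessel's inequality. With $D$ as in \eqref{D} and $\omega_z$ the harmonic measure at $z$, one has the identity
\begin{equation}\label{pyth}
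\int D(M,N)\,d\omega_z=\int D(M,M(z))\,d\omega_z+\int D(N,N(z))\,d\omega_z+D(M(z),N(z)).
\end{equation}
It says that cutting the system at $s$, with boundary conditions matched at $z$, lowers the total entropy by exactly $D(M_s(z),N_s(z))$. We make such cuts along a random walk descending to the real axis. The entropy stays nonnegative, so there cannot be many of them. Identity \eqref{pyth} is a relative of the step-by-step sum rules of \cite{KS} and of the entropy function of Bessonov and Denisov \cite{BD1}.

Section 2 states the general theorem and reduces it to a quantitative estimate. Section 3 contains the counting argument and Section 4 the exponential estimate. These are combined in Section 5. The applications are in Section 6.

\section{Weyl Functions and the Hyperbolic Plane}

We write $z=x+iy$. Let $d$ be the distance on the upper half-plane $\C_+$ given by the metric $|dw|/\im w$, and put
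\begin{equation}\label{D}
D(w,w')=\log\frac{|w-\overline{w'}|^2}{4\im w\,\im w'}=2\log\cosh\tfrac12d(w,w').
\end{equation}
Let $\omega_z(d\xi)=\pi^{-1}y\,|\xi-z|^{-2}d\xi$. An \emph{isometry} is a real M\"obius map of $\C_+$ onto itself. A \emph{Herglotz function} is a holomorphic map $\C_+\to\C_+$. The letters $C$ and $c$ denote positive absolute constants.

We use two classical facts. Holomorphic and antiholomorphic maps $\C_+\to\C_+$ do not increase $d$ (Schwarz--Pick). Every Herglotz function $G$ is outer, that is, $\log|G(z)|=\int\log|G(\xi+i0)|\,\omega_z(d\xi)$.

Let $(h_{jk}(s))_{j,k=1,2}$, $s\ge0$, be a real positive semidefinite matrix that is locally integrable and nonzero for almost every $s$. Set
\[
h_s(w)=h_{11}w^2+2h_{12}w+h_{22},\qquad
\rho_s(w)=\frac{h_{11}|w|^2+2h_{12}\re w+h_{22}}{\im w}.
\]
A \emph{Weyl family} is a family $(M_s)_{s\ge0}$ of Herglotz functions such that, for each $z$, the function $s\mapsto M_s(z)$ solves
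\begin{equation}\label{ric}
w'=-z\,h_s(w).
\end{equation}
This is the Riccati equation of a canonical system, and the Weyl functions of the tails of such a system form a Weyl family. Our general result is

\begin{theorem}\label{T:main}
Let $(M_s)$ be a Weyl family, and let $I$ be a bounded interval with $\int_I\log\im M_0(x+i0)\,dx>-\infty$. Then for almost every $x\in I$, the limits $M_s(x+i0)\in\C_+$ exist for all $s$, and
\[
\lim_{y\downarrow0}\ \sup_{s\ge0}\ d\bigl(M_s(x+iy),M_s(x+i0)\bigr)=0 .
\]
\end{theorem}

Only the following properties of \eqref{ric} will be needed.

\begin{proposition}\label{P:flow}
\begin{itemize}
\item[(i)] $\log\rho_s$ is $1$-Lipschitz with respect to $d$, and $|h_s(w)|\le\rho_s(w)\im w$.
\item[(ii)] Let $y\ge0$ and $s\le t$. The map $w(t)\mapsto w(s)$ defined by \eqref{ric} sends $\C_+$ into itself. It multiplies hyperbolic lengths at $w(t)$ by
\[
\exp\Bigl(-y\int_s^t\rho_\tau(w(\tau))\,d\tau\Bigr).
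\]
If $z$ is replaced by $\bar z$ in \eqref{ric}, the same is true of the map $w(s)\mapsto w(t)$.
\item[(iii)] For real $z=x$ and any $s,t$, the map $w(t)\mapsto w(s)$ is an isometry $\Theta^x_{s,t}$. For a Weyl family and $z=x+iy$,
\[
d\bigl(M_s(z),\Theta^x_{s,t}M_t(z)\bigr)\le y\,\Bigl|\int_s^t\rho_\tau(M_\tau(z))\,d\tau\Bigr| .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Write $h_s$ as a sum of squares of real affine functions $\ell$. Then $\rho_s$ is the sum of the functions $|\ell(w)|^2/\im w$. Each of these is a multiple of $1/\im\gamma(w)$ for an isometry $\gamma$. This gives (i).

For (ii), write $w=Y_1/Y_2$, where
\[
Y_1'=-z(h_{12}Y_1+h_{22}Y_2),\qquad Y_2'=z(h_{11}Y_1+h_{12}Y_2).
\]
The flux $\mathcal J=\im(Y_1\overline{Y_2})=|Y_2|^2\im w$ obeys $\mathcal J'=-y\rho\mathcal J$. So it increases as $s$ decreases, and $\C_+$ is preserved. The system is trace free, so the M\"obius map $w(t)\mapsto w(s)$ has derivative $Y_2(t)^2/Y_2(s)^2$. It therefore multiplies hyperbolic lengths by $\mathcal J(t)/\mathcal J(s)$. Replacing $z$ by $\bar z$ changes the sign of $y$.

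For (iii), note that the velocity of the curve $\tau\mapsto\Theta^x_{s,\tau}M_\tau(z)$ is the image of $-iy\,h_\tau(M_\tau(z))$ under an isometry. By (i), its hyperbolic speed is at most $y\rho_\tau(M_\tau(z))$.
\end{proof}

An isometry carries a vector field of the form $h_s$ to another one of that form. Hence, for $x_0\in\R$ and $r>0$,
\begin{equation}\label{resc}
z\mapsto\Theta^{x_0}_{0,s}M_s(x_0+rz)
\end{equation}
is again a Weyl family, for a different $h$. This lets us deduce Theorem \ref{T:main} from an estimate at unit scale. We write $M_s(\xi)$ for $M_s(\xi+i0)$, and $|X|$ for outer Lebesgue measure.

\begin{theorem}\label{T:quant}
There are absolute constants $C_0$ and $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, let $I\supset[-\delta^{-3},\delta^{-3}]$ be an interval, and let $w_0\in\C_+$. Suppose that $(M_s)$ is a Weyl family with
\[
S=\int_ID(M_0(\xi),w_0)\,\omega_i(d\xi)<\infty .
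\]
Then there is a set $X$ with $|X|\le C_0\delta^{-3}S$ such that, for all $x\in[-1,1]\setminus X$, $s\ge0$, and $0<y\le\frac18$,
\[
d\bigl(M_s(x+iy),M_s(x+\tfrac i8)\bigr)\le C_0\delta^{1/4}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}, given Theorem \ref{T:quant}]
For each $w\in\C_+$, the function $D(M_0(\cdot),w)$ is integrable on $I$. It is also $1$-Lipschitz in $w$. Apply Fatou's theorem for a countable dense set of $w$. It follows that for almost every $x_0\in I$,
\[
S(r)=\int_ID\bigl(M_0(\xi),M_0(x_0)\bigr)\,\omega_{x_0+ir}(d\xi)\to0\qquad\text{as }r\downarrow0 .
\]
Let $B_\delta$ be the measurable set of $x\in I$ at which
\[
\limsup_{y,y'\downarrow0}\ \sup_s\ d\bigl(M_s(x+iy),M_s(x+iy')\bigr)>2C_0\delta^{1/4}.
\]
If $x_0$ is an interior point of $I$ and $r$ is small, Theorem \ref{T:quant} applies to \eqref{resc} with $w_0=M_0(x_0)$. It gives
\[
|B_\delta\cap[x_0-r,x_0+r]|\le C_0\delta^{-3}S(r)\,r=o(r).
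\]
So $B_\delta$ has density zero almost everywhere and is a null set. Let $\delta\to0$ along a sequence, and use the completeness of $(\C_+,d)$.
\end{proof}

\section{Cutting the Half-Line}

In Sections 3 and 5 we work in the setting of Theorem \ref{T:quant}, and we take $\delta_0$ as small as is needed. That theorem is trivial when $S>\delta^3$, so we assume $S\le\delta^3$. We take $\int_0^s\rho_\tau(M_\tau(i))\,d\tau$ as the new variable $s$. Then
\begin{equation}\label{norm}
\rho_s(M_s(i))=1\quad\text{for almost every }s .
\end{equation}
Define $N_s(z)$ by
\begin{equation}\label{left}
\partial_sN_s=-\bar z\,h_s(N_s),\qquad N_0(z)=w_0 .
\end{equation}
By Proposition \ref{P:flow}, $N_s$ is an antiholomorphic map $\C_+\to\C_+$. Put
\[
\Delta_s(z)=d(M_s(z),N_s(z)).
\]
By Schwarz--Pick, $\Delta_s$ is $2$-Lipschitz. Our aim in this section is to show that it is seldom large. We begin with a local form of \eqref{pyth}.

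\begin{proposition}\label{P:cut}
Let $M$ be a holomorphic and $N$ an antiholomorphic map $\C_+\to\C_+$, with boundary values in $\C_+$ almost everywhere on $I$. Fix $z$ with $\omega_z(\R\setminus I)\le\frac12$, and put $A=M(z)$, $B=N(z)$. Then
\[
\int_I\bigl[D(M,N)-D(M,A)-D(N,B)\bigr]\,d\omega_z\ \ge\ \tfrac12D(A,B)-5\,\omega_z(\R\setminus I).
\]
\end{proposition}

\begin{proof}
The integrand equals
\[
\Psi=\log\frac{4\im A\,\im B\;|M-\bar N|^2}{|M-\bar A|^2\,|B-\bar N|^2}.
\]
The functions $M-\bar N$, $M-\bar A$, and $B-\bar N$ are Herglotz, hence outer. So
\[
\int_\R\Psi\,d\omega_z=\Psi(z)=D(A,B).
\]
This is \eqref{pyth}. It remains to bound $\Psi$ from above off $I$. We have
\[
|M-\bar N|\le|M-\bar A|+|A-\bar B|+|B-\bar N|,
\]
as well as $|M-\bar A|\ge\im A$, $|B-\bar N|\ge\im B$, and $\im A+\im B\le|A-\bar B|$. Thus
\[
\frac{|M-\bar N|}{|M-\bar A|\,|B-\bar N|}\le\frac{2|A-\bar B|}{\im A\,\im B}.
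\]
Hence $\Psi\le D(A,B)+\log64\le D(A,B)+5$ everywhere, and the claim follows.
\end{proof}

At real energies, $M_s$ and $N_s$ move by the same isometries. So $D(M_s(\xi),N_s(\xi))=D(M_0(\xi),w_0)$ for almost every $\xi\in I$. Moreover,
\begin{equation}\label{tail}
\omega_z(\R\setminus I)\le C\delta^3y\qquad\text{for }|x|\le5,\ y\le1 .
\end{equation}
Proposition \ref{P:cut} with $z=i$ now gives $D(M_s(i),N_s(i))\le C\delta^3$. In particular,
\begin{equation}\label{top}
\Delta_s(i)\le1\quad\text{for all }s .
\end{equation}

Call $z\in\C_+$ \emph{tame} if, for every $s$, both $M_s(z)$ and $N_s(z)$ lie within distance $15$ of $M_s(i)$. A \emph{tile} is a pair $P=(s_P,z_P)$, where $z_P=x_P+iy_P\in\C_+$. For $0<\lambda\le\delta$, we say that the tile $(s,z)$ is \emph{$\lambda$-bad} if
\[
|x|\le4,\qquad y\le\tfrac12,\qquad z\text{ is tame},\qquad\Delta_s(z)>\lambda+\delta\sqrt y .
\]
The term $\delta\sqrt y$ is there to absorb the error \eqref{tail}.

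\begin{theorem}\label{T:count}
Let $K=C_1\log(1/\lambda)$, where $C_1$ is a large absolute constant. There is a family $\mathcal P(\lambda)$ of $\lambda$-bad tiles with
\begin{equation}\label{bessel}
\sum_{P\in\mathcal P(\lambda)}y_P\le C\lambda^{-3}S,
\end{equation}
such that for every $\lambda$-bad tile $(s,z)$, some $P\in\mathcal P(\lambda)$ satisfies
\begin{equation}\label{dom}
y_P\ge y/2,\qquad|x-x_P|\le2y_P,\qquad|s-s_P|\le4K/y .
\end{equation}
\end{theorem}

\begin{proof}
Call $P$ and $P'$ \emph{neighbors} if
\[
|x_P-x_{P'}|\le\max(y_P,y_{P'})\quad\text{and}\quad|s_P-s_{P'}|\le\frac{2K}{\min(y_P,y_{P'})}.
\]
Among the $\lambda$-bad tiles with $y>\frac14$, choose a maximal family in which no two distinct tiles are neighbors. Enlarge it to a maximal such family among those with $y>\frac18$, and continue in this way. Let $\mathcal P(\lambda)$ be the union. Every $\lambda$-bad tile is then a neighbor of a chosen tile of at least half its height, which gives \eqref{dom}. It suffices to prove \eqref{bessel} for a finite subfamily $\mathcal F$.

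\smallskip
\emph{Step 1: Blocks.} A \emph{block} is an interval $\beta$ of positions, together with solutions $M^\beta_s$ of \eqref{ric} and $N^\beta_s$ of the equation in \eqref{left}, for $s\in\beta$. These are holomorphic and antiholomorphic maps $\C_+\to\C_+$, respectively. The \emph{density} of the block is
\[
e_\beta(\xi)=D\bigl(M_s^\beta(\xi),N_s^\beta(\xi)\bigr)\geq0,\qquad\xi\in I .
\]
It does not depend on $s$. We start with one block, the whole half-line with $M_s$ and $N_s$.

To \emph{cut} $\beta$ at $(s,z)$, we split it at $s$ into two blocks. The left one keeps $N^\beta$, and its $M$ is the solution whose value at $s$ is the constant $N^\beta_s(z)$. The right one keeps $M^\beta$, and its $N$ is the solution whose value at $s$ is the constant $M_s^\beta(z)$. The two new densities are the two subtracted terms in Proposition \ref{P:cut}. So, if $e$ is the sum of the densities of all the blocks, the cut lowers $\int_Ie\,d\omega_z$ by at least
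\begin{equation}\label{drop}
\tfrac12D\bigl(M_s^\beta(z),N_s^\beta(z)\bigr)-5\,\omega_z(\R\setminus I).
\end{equation}

\smallskip
\emph{Step 2: A random walk.} Let $Z$ start at $i$ and visit the heights of the tiles of $\mathcal F$ in decreasing order. In passing from height $y'$ to height $y$, its real part receives an independent Cauchy increment of scale $y'-y$. By the semigroup property of the Poisson kernel, $\int_Ie\,d\omega_Z$ is a martingale for each fixed $e\geq0$.

Say that $P$ is \emph{hit} if, at height $y_P$, the walk satisfies $|\re Z-x_P|\le\lambda y_P/8$. Since $y_P\le\frac12$ and $|x_P|\le4$, this has probability at least $c\lambda y_P$.

Go through the tiles in order of decreasing height, breaking ties in a fixed way. If $P$ is hit and $s_P$ is more than $K/y_P$ away from all earlier cuts, then cut the block containing $s_P$ at $(s_P,Z)$. Otherwise do nothing.

\smallskip
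\emph{Step 3: There are few cuts.} We claim that whenever a block $\beta$ is cut at $(s,Z)$,
\begin{equation}\label{close}
d\bigl(M_s^\beta(Z),M_s(Z)\bigr)\le\lambda/8,\qquad d\bigl(N_s^\beta(Z),N_s(Z)\bigr)\le\lambda/8 .
\end{equation}
We use induction on the cuts. Since $Z$ is within distance $\lambda/8$ of a tame point, $M_t(Z)$ and $N_t(Z)$ are within $16$ of $M_t(i)$ for all $t$. By the induction hypothesis, the constants imposed at an earlier cut $t$ are therefore within $17$ of $M_t(i)$.

If the right end of $\beta$ is not a cut, then $M^\beta=M$. Otherwise it is a cut $t>s+K/\im Z$. Join $M_t^\beta(Z)$ to $M_t(Z)$ by a geodesic, of length at most $33$, and let this curve flow backward under \eqref{ric}. Its length does not increase, so at each position $\tau$ it lies within $49$ of $M_\tau(i)$. By \eqref{norm} and Proposition \ref{P:flow}(i), $\rho_\tau\ge e^{-49}$ along it. By Proposition \ref{P:flow}(ii), its length at $s$ is at most $33\exp(-e^{-49}K)$. This is at most $\lambda/8$ if $C_1$ is large. The argument for $N$ is the same, with the forward flow. This proves \eqref{close}.

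When the cut is made for the tile $P$, we have $d(Z,z_P)\le\lambda/8$. By \eqref{close} and the Lipschitz bound on $\Delta_s$,
\[
d\bigl(M_s^\beta(Z),N_s^\beta(Z)\bigr)\ge\tfrac12\lambda+\delta\sqrt{y_P}.
\]
By \eqref{tail}, the quantity \eqref{drop} is at least $c(\lambda^2+\delta^2y_P)-C\delta^3y_P\ge c\lambda^2$.

Thus $\int_Ie\,d\omega_Z$ starts at $S$ and is nonnegative. It keeps its conditional expectation when the walk moves, and it drops by at least $c\lambda^2$ at each cut. Hence
\begin{equation}\label{cuts}
\mathbb E\,\#\{\text{cuts}\}\le C\lambda^{-2}S .
\end{equation}

\smallskip
\emph{Step 4: Most hits are cuts.} Say that $P'$ \emph{obstructs} $P\ne P'$ if $y_P\le y_{P'}$ and $|s_P-s_{P'}|\le K/y_P$. If $P$ is hit but produces no cut, then it is obstructed by some tile that is also hit.

Fix $P'$. The tiles $P$ that it obstructs are not its neighbors, so $|x_P-x_{P'}|>y_{P'}$. No two of them are neighbors of each other, although their positions satisfy the second condition in the definition. So the intervals $(x_P-y_P/2,\,x_P+y_P/2)$ are disjoint. These intervals lie in $\{|\xi-x_{P'}|>y_{P'}/2\}$.

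Given that $P'$ is hit, the probability that such a $P$ is hit is at most $C\lambda\,y_Py_{P'}|x_P-x_{P'}|^{-2}$. (It is zero if the heights are equal.) The sum over $P$ is at most
\[
C\lambda\,y_{P'}\int_{|\xi-x_{P'}|>y_{P'}/2}\frac{d\xi}{|\xi-x_{P'}|^2}\le C\lambda\le\frac12 .
\]
Therefore $\mathbb E\,\#\{\text{hits}\}\le\mathbb E\,\#\{\text{cuts}\}+\frac12\mathbb E\,\#\{\text{hits}\}$. Since $\mathbb E\,\#\{\text{hits}\}\ge c\lambda\sum_{\mathcal F}y_P$, the bound \eqref{bessel} follows from \eqref{cuts}.
\end{proof}

\section{Estimates at a Single Position}

In this section, $M$ is any holomorphic and $N$ any antiholomorphic map $\C_+\to\C_+$, and $\Delta=d(M,N)$. We show that $M$ moves little in regions where $\Delta$ is small.

\begin{lemma}\label{L:der}
If $\Delta\le\lambda$ on the disc $\{|z'-z|\le y/2\}$, then $y|M'(z)|/\im M(z)\le C\lambda$.
\end{lemma}

\begin{proof}
Map $\C_+$ conformally onto the unit disc, sending $M(z)$ to $0$. Then $M$ and $N$ become a holomorphic function $f$ and an antiholomorphic function $g$, with $|f-g|\le\Delta$. As $f-g$ is harmonic,
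\[
|f'(z)|=|\partial_z(f-g)(z)|\le C\lambda/y .
\]
Finally, $|M'(z)|/\im M(z)=2|f'(z)|$.
\end{proof}

Lemma \ref{L:der} allows a displacement of order $\lambda$ on each dyadic scale. The next result says that, above most points, these displacements do not accumulate. Its proof adapts the classical argument for the exponential integrability of conjugate functions. Define the truncated cone
\[
\Gamma(x,y)=\{x'+iy':\ |x'-x|\le5y',\ \ y/4\le y'\le\tfrac12\}.
\]

\begin{proposition}\label{P:tree}
Let $Q$ be an interval of length $\eta\le\frac18$, and let $\lambda$ be sufficiently small. Let $Y$ be the set of $x\in Q$ for which there is a $y\in(0,\eta]$ with
\[
\Delta\le\lambda\ \text{ on }\ \Gamma(x,y)\cap\{y'\le2\eta\}
\quad\text{and}\quad
d\bigl(M(x+iy),M(x+i\eta)\bigr)>\lambda^{1/4}.
\]
Then $|Y|\le C\eta\exp(-c\lambda^{-1/2})$.
\end{proposition}

\begin{proof}
Suppose $Y$ is not empty. For each $x\in Y$, fix such a $y=y(x)$. On the convex set
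\[
T(x)=\{x'+iy':\ |x'-x|\le2y',\ \ y(x)/2\le y'\le\eta\}
\]
we have $\Delta\le\lambda$, and Lemma \ref{L:der} gives $y'|M'|/\im M\le C\lambda$. This set contains the segment $3Q+i\eta$, where $3Q$ is the concentric triple of $Q$. After applying an isometry to $M$ and $N$, we may therefore assume that
\begin{equation}\label{lid}
d(M,i)\le C\lambda\quad\text{on }3Q+i\eta .
\end{equation}
Then $d(M(x+iy(x)),i)\ge\frac12\lambda^{1/4}$ for $x\in Y$. Now
\[
2\cosh d(w,i)=\frac1{\im w}+\frac1{\im(-1/w)} .
\]
So each $x\in Y$ satisfies
\begin{equation}\label{low}
1/\im M(x+iy(x))\ge1+c\lambda^{1/2},
\end{equation}
or else the same inequality with $-1/M$ in place of $M$. The isometry $w\mapsto-1/w$ fixes $i$. It is thus enough to estimate the set $Y_1$ of those $x\in Y$ for which \eqref{low} holds.

The function $2i/(M-\bar N)$ is holomorphic in $\C_+$ and has positive real part. Put
\[
F=\Bigl(\frac{2i}{M-\bar N}\Bigr)^{p},\qquad p=\frac1{10\lambda}.
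\]
Where $\Delta\le\lambda$, we have $M-\bar N=2i\,(1+\varepsilon)\im M$ with $|\varepsilon|\le\lambda$. At such points,
\begin{equation}\label{F}
|\arg F|\le\tfrac15,\qquad\tfrac12(\im M)^{-p}\le|F|\le2(\im M)^{-p}.
\end{equation}

Take finitely many points $x_j\in Y_1$, with heights $y_j=y(x_j)$, such that the intervals $[x_j-y_j,x_j+y_j]$ are disjoint. Let
\[
\phi(\xi)=\min\Bigl\{\eta,\ \min_j\bigl(y_j+|\xi-x_j|\bigr)\Bigr\},\qquad\xi\in3Q .
\]
Then $|\phi'|\le1$, and $\phi=\eta$ at the ends of $3Q$. The graph of $\phi$ lies in $\bigcup_jT(x_j)$, so \eqref{F} holds on it. Since $\frac15+\frac\pi4<\frac\pi2$, Cauchy's theorem and \eqref{lid} give
\begin{equation}\label{cauchy}
c\int_{3Q}|F(\xi+i\phi(\xi))|\,d\xi\le\re\int_{\text{graph}}F\,dz=\re\int_{3Q}F(\xi+i\eta)\,d\xi\le C\eta .
\end{equation}

If $|\xi-x_j|\le y_j/2$, the disjointness of the intervals shows that $y_j/2\le\phi(\xi)\le3y_j/2$. So $\xi+i\phi(\xi)$ lies in $T(x_j)$, at bounded hyperbolic distance from $x_j+iy_j$. The values of $M$ at these two points are then within distance $C\lambda$. By \eqref{low} and \eqref{F},
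\[
|F(\xi+i\phi(\xi))|\ge c\exp(c\lambda^{-1/2}).
\]
Now \eqref{cauchy} yields $\sum_jy_j\le C\eta\exp(-c\lambda^{-1/2})$. The Vitali covering lemma gives the same bound for $|Y_1|$.
\end{proof}

\section{Summing Over Thresholds}

We can now give the

\begin{proof}[Proof of Theorem \ref{T:quant}]
For $k\ge0$, put $\lambda_k=2^{-k}\delta$, $K_k=C_1\log(1/\lambda_k)$, and $\mathcal P_k=\mathcal P(\lambda_k)$. For a tile $P$, let $Q_P=[x_P-12y_P,x_P+12y_P]$. Suppose that $(s',z')$ is $\lambda_k$-bad and that $z'$ lies in some cone $\Gamma(x,y)$. Then the tile $P\in\mathcal P_k$ provided by \eqref{dom} has
\begin{equation}\label{shadow}
x\in Q_P,
\end{equation}
because $|x-x_P|\le5y'+2y_P\le12y_P$.

\smallskip
\emph{Step 1: The exceptional set.} We put into $X$ all the intervals $Q_P$ with $P\in\mathcal P_0$. Next, for each $k\geq0$ and each $P\in\mathcal P_{k+1}$, cover $Q_P$ by intervals $Q$ of length
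\[
\eta_P=\tfrac18\min(y_P,4^{-k})
\]
and of total length at most $Cy_P$. For each such $Q$, we put into $X$ the set $Y$ of Proposition \ref{P:tree} for $M=M_{s_P}$, $N=N_{s_P}$, and $\lambda=2\lambda_k$. By \eqref{bessel},
\[
|X|\le C\delta^{-3}S+CS\sum_{k\ge0}\lambda_{k+1}^{-3}\exp(-c\lambda_k^{-1/2})\le C\delta^{-3}S .
\]
For the rest of the proof, fix $x\in[-1,1]\setminus X$.

\smallskip
\emph{Step 2: An induction on the height.} Call $y_*\in(0,\frac18]$ \emph{admissible} if, for all $s$ and all $y\in[y_*,\frac18]$, both $M_s(x+iy)$ and $N_s(x+iy)$ lie within distance $10$ of $M_s(i)$. We have $d(x+\frac i8,i)\le3$. So $\frac18$ is admissible, by Schwarz--Pick and \eqref{top}.

We will show that if $y_*$ is admissible, then for all $s$,
\begin{equation}\label{goal}
d\bigl(M_s(x+iy_*),M_s(x+\tfrac i8)\bigr)\le C\delta^{1/4},\qquad\Delta_s(x+iy_*)\le2\delta .
\end{equation}
For small $\delta$, this puts $M_s(x+iy_*)$ and $N_s(x+iy_*)$ within $5$ of $M_s(i)$. By Schwarz--Pick, $y_*/2$ is then admissible too. Hence every height is admissible, and \eqref{goal} proves the theorem.

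So let $y_*$ be admissible, and fix $s$. Every point of $\Gamma(x,y_*)$ is within distance $5$ of the segment $x+i[y_*,\frac18]$. Consequently,
\begin{equation}\label{tame}
\text{every point of }\Gamma(x,y_*)\text{ is tame.}
\end{equation}
These points also have $|x'|\le4$. So if $z'\in\Gamma(x,y_*)$ and $(s',z')$ is not $\lambda_k$-bad, then $\Delta_{s'}(z')\le\lambda_k+\delta\sqrt{y'}$.

\smallskip
\emph{Step 3: Dividing the vertical segment.} Call a height $y\in[y_*,\frac18]$ \emph{$k$-clean} if there is no $\lambda_k$-bad tile $(s',z')$ with
\[
z'\in\Gamma(x,y)\quad\text{and}\quad|s'-s|\le1/y .
\]
Any height above a $k$-clean height is $k$-clean, and a $(k+1)$-clean height is $k$-clean. By \eqref{shadow} and the choice of $X$, all heights are $0$-clean. This already gives the second half of \eqref{goal}.

Let $y_k$ be the infimum of the $k$-clean heights, with $y_k=\frac18$ if there are none. Then
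\[
y_*=y_0\le y_1\le y_2\le\dots\le\tfrac18 .
\]
Write $m(y)=M_s(x+iy)$. By Lemma \ref{L:der},
\begin{equation}\label{speed}
\frac{|m'(y)|}{\im m(y)}\le C\,\frac{\lambda_k+\delta\sqrt y}{y}\qquad\text{for }y_k<y\le\tfrac18 .
\end{equation}
Above $y_\infty=\lim y_k$, this holds for every $k$. Hence $d(m(y_\infty),m(\frac18))\le C\delta$. It remains to prove that
\begin{equation}\label{piece}
d\bigl(m(y_k),m(y_{k+1})\bigr)\le C\lambda_k^{1/4}+C\delta\bigl(\sqrt{y_{k+1}}-\sqrt{y_k}\bigr),
\end{equation}
since summing this over $k$ gives the first half of \eqref{goal}.

\smallskip
\emph{Step 4: Proof of \eqref{piece}.} We may suppose that $y_k<y_{k+1}$. Put $\tilde y=\lambda_k^2\,y_{k+1}$. Integrate \eqref{speed} from $\max(y_k,\tilde y)$ to $y_{k+1}$. The result is at most
\[
C\lambda_k\log(1/\lambda_k)+C\delta\bigl(\sqrt{y_{k+1}}-\sqrt{y_k}\bigr).
\]
If $\tilde y\le y_k$, we are done. Otherwise we must show that $d(m(y),m(\tilde y))\le C\lambda_k^{1/4}$ for $y_k<y\le\tilde y$, and then let $y\downarrow y_k$.

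The height $\max(y_*,y_{k+1}/2)$ is not $(k+1)$-clean. So there is a $\lambda_{k+1}$-bad tile $(s',z')$ in the cone above $x$, with $y'\ge y_{k+1}/8$ and $|s'-s|\le2/y_{k+1}$. By \eqref{dom} and \eqref{shadow}, there is a $P\in\mathcal P_{k+1}$ with
\[
x\in Q_P,\qquad y_P\ge y_{k+1}/16,\qquad|s-s_P|\le CK_{k+1}/y_{k+1}.
\]
For small $\delta$ it follows that
\begin{equation}\label{coh}
\tilde y\le\eta_P,\qquad\tilde y\,|s-s_P|\le CK_{k+1}\lambda_k^2\le\lambda_k .
\end{equation}

Let $y_k<y\le\tilde y$. Then $y$ is $k$-clean, and $|s_P-s|\le1/y$ by \eqref{coh}. So no tile $(s_P,z')$ with $z'\in\Gamma(x,y)$ is $\lambda_k$-bad. When $y'\le2\eta_P$, we have $\delta\sqrt{y'}\le\lambda_k$. Therefore
\[
\Delta_{s_P}\le2\lambda_k\quad\text{on }\Gamma(x,y)\cap\{y'\le2\eta_P\}.
\]
Since $x\notin X$, it follows that $M_{s_P}(x+iy)$ is within $(2\lambda_k)^{1/4}$ of $M_{s_P}(x+i\eta_P)$. This applies also to $y=\tilde y$, and so
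\[
d\bigl(M_{s_P}(x+iy),M_{s_P}(x+i\tilde y)\bigr)\le C\lambda_k^{1/4}.
\]

Finally we pass from $s_P$ to $s$. By \eqref{norm}, \eqref{tame}, and Proposition \ref{P:flow}(i), we have $\rho_\tau(M_\tau(z))\le e^{15}$ at both $z=x+iy$ and $z=x+i\tilde y$. For these two points, Proposition \ref{P:flow}(iii) and \eqref{coh} give
\[
d\bigl(M_s(z),\Theta^x_{s,s_P}M_{s_P}(z)\bigr)\le C\lambda_k .
\]
The isometry is the same for both. Hence $d(m(y),m(\tilde y))\le C\lambda_k^{1/4}$, as required.
\end{proof}

\section{Bounded Solutions and Orthogonal Polynomials}

The Weyl functions in our applications solve equations that differ from \eqref{ric} only by isometries independent of $z$. These can be removed without changing any hyperbolic distance.

Suppose that Herglotz functions $m_0,m_1,\dots$ obey
\begin{equation}\label{rec}
m_{n-1}(z)=\gamma_n\,\psi^z_1\,\tilde\gamma_n\,m_n(z).
\end{equation}
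Here $\gamma_n$ and $\tilde\gamma_n$ are isometries, and $\psi_t^z$ is the backward flow of \eqref{ric} for time $t$, with a fixed $h$. Put $g_0=\mathrm{id}$ and $g_n=g_{n-1}\gamma_n\tilde\gamma_n$. Then
\[
M_s(z)=g_{n-1}\gamma_n\,\psi^z_{n-s}\,\tilde\gamma_n\,m_n(z),\qquad n-1\le s\le n,
\]
defines a Weyl family with $M_n=g_nm_n$. So Theorems \ref{T:main} and \ref{T:quant} apply to the sequence $(m_n)$.

\begin{proof}[Proof of Theorem 4]
We may assume that $I$ is bounded. Let $m_n$ be the Stieltjes transform of the spectral measure of $J$ with its first $n$ rows and columns removed. Then $\im m_0(x+i0)=\pi\mu'(x)$ almost everywhere, and
\begin{equation}\label{strip}
-1/m_{n-1}(z)=z-b_n+a_n^2m_n(z).
\end{equation}
This has the form \eqref{rec}, with $h=1$ and $\psi^z_t(w)=w+tz$. So for almost every $x\in I$,
\begin{equation}\label{unif}
\sup_n\,d\bigl(m_n(x+iy),m_n(x)\bigr)\to0\quad\text{as }y\downarrow0 .
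\end{equation}
Fix such an $x$. For $z\in\C_+$ we have $|m_n(z)|\le1/y$ and $\im m_n(z)\ge y(\|J\|+|z|)^{-2}$. Together with \eqref{unif}, this shows that the points $m_n(x)$ lie in a compact subset of $\C_+$.

Define $u(0)=1$ and $u(n+1)=-a_nm_n(x)u(n)$. By \eqref{strip}, $u$ is a solution at energy $x$. The imaginary part of \eqref{strip} shows that $a_n^2|u(n)|^2\im m_n(x)$ is independent of $n$. Hence
\begin{equation}\label{flux}
|u(n+1)|^2=\im m_0(x)\,\frac{|m_n(x)|^2}{\im m_n(x)} .
\end{equation}
So $u$ is bounded. Since $u(1)/u(0)$ is not real, $u$ and $\bar u$ span all the solutions.

If $a_n\to1$ and $b_n\to0$, then $m_n(z)$ tends to the free $m$-function for each $z\in\C_+$. The boundary value of that function at $x=2\cos k$ is $-e^{-ik}$. By \eqref{unif} we may interchange the two limits, so $m_n(x)\to-e^{-ik}$. Thus $u(n+1)/u(n)\to e^{-ik}$. By \eqref{flux}, $|u(n)|^2\to\pi\mu'(x)/\sin k$. A constant multiple of $u$ satisfies \eqref{asym}.
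\end{proof}

The continuum case is no harder.

\begin{theorem}\label{T:cont}
Let $V\in L^2(0,\infty)$ be real. For almost every $k>0$, the equation $-u''+Vu=k^2u$ has a solution with $|u(s)|\to1$ and $u'(s)/u(s)\to ik$ as $s\to\infty$. In particular, all its solutions are bounded.
\end{theorem}

\begin{proof}
The Weyl function $m_s$ of the operator on $(s,\infty)$ obeys $\partial_sm_s=V-z-m_s^2$. At $z=0$ this equation generates isometries. Removing them as in \eqref{resc} gives a Weyl family. By \cite{DeK,KS2}, $\log\im m_0(x+i0)$ is integrable on compact subintervals of $(0,\infty)$. Also, $m_s(z)\to i\sqrt z$ as $s\to\infty$, for each $z\in\C_+$. So Theorem \ref{T:main} gives $m_s(k^2+i0)\to ik$ for almost every $k$. A solution with $u'/u=m_s(k^2+i0)$ has $|u|^2\im m_s$ constant, and the result follows.
\end{proof}

We turn last to the unit circle, using the notation of \cite{OPUC}. Take a probability measure of infinite support, with absolutely continuous part $w(\theta)\frac{d\theta}{2\pi}$. Let $\varphi_n$ be its orthonormal polynomials, $\alpha_n$ its Verblunsky coefficients, and $f_n$ its Schur iterates. For $|\zeta|<1$,
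\begin{equation}\label{schur}
f_n(\zeta)=\frac{\alpha_n+\zeta f_{n+1}(\zeta)}{1+\bar\alpha_n\zeta f_{n+1}(\zeta)} .
\end{equation}
We need two known formulas. The first is Khrushchev's \cite{Khr}. It holds almost everywhere on the circle, where $|\varphi_n/\varphi_n^*|=1$:
\begin{equation}\label{khr}
|\varphi_n|^2w=\frac{1-|f_n|^2}{|1-\zeta f_n\varphi_n/\varphi_n^*|^2}.
\end{equation}
The second is Szeg\H o's theorem in the following form (see \cite{OPUC}):
\begin{equation}\label{boyd}
\int_0^{2\pi}\log\frac1{1-|f_n(e^{i\theta})|^2}\,\frac{d\theta}{2\pi}=\sum_{j\ge n}\log\frac1{1-|\alpha_j|^2}.
\end{equation}

\begin{theorem}\label{T:opuc}
\begin{itemize}
\item[(i)] Suppose that $\alpha_n\to0$ and that $\log w$ is integrable on an arc. Then $f_n(e^{i\theta})\to0$ and $|\varphi_n(e^{i\theta})|^2w(\theta)\to1$ almost everywhere on that arc. In particular, if $\sum|\alpha_n|^2<\infty$, this holds almost everywhere on the circle.
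\item[(ii)] For $0<\varepsilon<1$,
\[
\bigl|\{\theta\in[0,2\pi):\ \sup_n|f_n(e^{i\theta})|>\varepsilon\}\bigr|\le C\varepsilon^{-12}\sum_n|\alpha_n|^2 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Put $\zeta=e^{iz}$, and define $m_n$ by $f_n(e^{iz})=(m_n(z)-i)/(m_n(z)+i)$. In these coordinates, multiplication by $e^{itz}$ becomes the backward flow of \eqref{ric} with $h(w)=\frac12(1+w^2)$. So \eqref{schur} has the form \eqref{rec}. Note that
\[
D(m_n,i)=-\log(1-|f_n|^2).
\]

(i) By \eqref{khr} with $n=0$, the function $\log(1-|f_0|^2)$ is integrable on the arc. So Theorem \ref{T:main} applies. Since $\alpha_n\to0$, we have $f_n(\zeta)\to0$ for each $|\zeta|<1$. Interchanging limits gives $f_n(e^{i\theta})\to0$ almost everywhere on the arc. Now use \eqref{khr}.

(ii) Let $\Sigma=\sum|\alpha_n|^2$. We may assume that $\Sigma\le c\varepsilon^{12}$, since otherwise the bound is trivial. By \eqref{boyd}, $\|f_n\|_{H^2}^2\le2\Sigma$. Hence $|f_n(\zeta)|\le C\sqrt\Sigma\le\varepsilon/2$ for $|\zeta|=e^{-1/8}$ and all $n$.

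Apply Theorem \ref{T:quant} to \eqref{resc} with $r=1$, $I=\R$, $w_0=i$, and $\delta=c\varepsilon^4$. Do this for four values of $x_0$ whose unit neighborhoods cover $[0,2\pi)$. In each case \eqref{boyd} gives $S\le C\Sigma$. Euclidean distance in the disc is at most hyperbolic distance. So outside a set of measure $C\varepsilon^{-12}\Sigma$, we have $|f_n(e^{i\theta})-f_n(e^{i\theta-1/8})|\le\varepsilon/2$ for all $n$.
\end{proof}

\end{document}
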